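\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\SL}{\mathrm{SL}_2}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dist}{dist}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{defn}[theorem]{Definition}

\begin{document}

\title{Spectral gaps for congruence covers of thin groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For a finitely generated subgroup of $\SL(\Z)$ with critical exponent $\delta$, Gamburd bounded the spectral parameters of the new Laplace eigenfunctions at large prime level by $\frac56$.
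We lower this bound to $\frac{\delta}{2}+\frac{39}{128}+\varepsilon$, allow arbitrary levels, and prove the corresponding result in every dimension; for the Apollonian group the bound is $1.2623$.
The proof compares a vector valued eigenfunction with its tensor square, to which the spectral gap of the ambient lattice applies.
\end{abstract}

\section{Introduction}
\label{A}
In \cite{Ga02} Gamburd extended Selberg's theorem on small eigenvalues to finitely generated subgroups $\Gamma$ of $\SL(\Z)$, possibly of infinite index.
He showed that if the critical exponent $\delta$ of $\Gamma$ exceeds $\frac56$, then for large primes $p$ the congruence cover $\Gamma(p)\backslash\HH^2$ has no new eigenvalue $s(1-s)$ with $s>\frac56$.
Our purpose is to get below $\frac56$ for all these groups, including the noncongruence subgroups of finite index, and at all levels.
The argument works in every dimension, and it yields a numerical spectral gap for the Apollonian group.

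\smallskip

We begin with the notation needed for the statement.
Let $\HH=\HH^n$, $n\geq2$, be real hyperbolic space, let $\Delta\geq0$ be its Laplace operator, and put $\rho=\frac{n-1}{2}$.
Integrals over $\HH$ are taken with respect to the hyperbolic volume.
For a discrete group $G$, an \emph{eigenfunction on $G\backslash\HH$ with parameter} $s\in(\rho,2\rho]$ is a function $u\in L^2(G\backslash\HH)$ with
\[
\Delta u=s(2\rho-s)\,u .
\]

Throughout we fix a group $\Lambda$, a nonempty family $\NN$ of subgroups and a number $s_0\in(\rho,2\rho)$ with the following properties:
\begin{enumerate}
\item
$\Lambda$ acts on $\HH$ by isometries, the kernel of the action is finite and the image is a lattice.
\item
The members of $\NN$ are normal subgroups of finite index in $\Lambda$, and the intersection of two members is a member.
\item
For each $N\in\NN$ the spectrum of $\Delta$ on the orthogonal complement of the constants in $L^2(N\backslash\HH)$ lies in $[s_0(2\rho-s_0),\infty)$.
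\end{enumerate}
The principal congruence subgroups of $\SL(\Z)$ form such a family with $s_0=\frac{39}{64}$, by the bound $\lambda_1\geq\frac14-(\frac7{64})^2$ of Kim and Sarnak \cite{KS03}.
If $\OO$ is the ring of integers of an imaginary quadratic field, the principal congruence subgroups of $\SL(\OO)$ form such a family with $s_0=\frac{39}{32}$, by the bound $\lambda_1\geq1-(\frac7{32})^2$ of Blomer and Brumley \cite{BB11}.

We also fix a subgroup $\Gamma\subset\Lambda$ which is \emph{geometrically finite}, in the sense that it has a fundamental polyhedron with finitely many sides.
Its \emph{critical exponent} $\delta$ is the abscissa of convergence of $\sum_{\gamma\in\Gamma}e^{-s\dist(x,\gamma x)}$.
We assume $\delta>s_0$.

\smallskip

Our main result, Theorem~\ref{E2}, says that for every $\varepsilon>0$ there is one $N_0\in\NN$ such that all eigenfunctions with parameter
\begin{equation}
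\label{A1}
s>\frac{\delta+s_0}{2}+\varepsilon ,
\end{equation}
on all the covers $(\Gamma\cap N)\backslash\HH$ with $N\in\NN$, are invariant under $\Gamma\cap N_0$.
The table compares the resulting bounds for new parameters with the best earlier ones known to us, omitting $\varepsilon$.
\begin{center}
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{lll}
$\Gamma$ & earlier bound & bound (\ref{A1})\\
\hline
finite index in $\SL(\Z)$ & $\frac56$ \cite{Ga02} & $\frac{103}{128}$\\
Schottky in $\SL(\Z)$ & $\frac\delta6+\frac23$ if $\delta>\frac45$ \cite{CM23} & $\frac\delta2+\frac{39}{128}$ if $\delta>\frac{39}{64}$\\
general in $\SL(\Z)$ & $\frac56$ if $\delta>\frac56$ \cite{Ga02} & $\frac\delta2+\frac{39}{128}$ if $\delta>\frac{39}{64}$\\
in $\SL(\OO)$ & $\frac{11}6$ if $\delta>\frac{11}6$ \cite{Ma15} & $\frac\delta2+\frac{39}{64}$ if $\delta>\frac{39}{32}$
\end{tabular}
\end{center}
The earlier bounds come with restrictions on the level.
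The Apollonian group has $\delta=1.30568\ldots$, which is below $\frac{11}6$ but above $\frac{39}{32}$.

In \S\ref{B} we collect what we need about averages over balls.
In \S\ref{C} we pass from eigenfunctions on a cover to eigenfunctions with values in an irreducible representation $\pi$ of $\Lambda/N$.
The central step is in \S\ref{D}.
The squared matrix coefficients of $\pi$ are nonnegative, so a sum of them over $\Gamma$ may be extended to $\Lambda$.
They are also matrix coefficients of $\pi\otimes\overline{\pi}$, so property~3 bounds the extended sum, apart from a term of relative size $1/\dim\pi$.
The main result and its consequences follow in \S\ref{E}.

A uniform gap of unspecified size is known for much thinner groups, through sum-product methods; see \cite{BG08}, \cite{BGS11}, \cite{BV12}.
For the Apollonian group see also Varj\'u's appendix to \cite{BK14}.
The numerical value matters in applications of the sieve and of the circle method such as \cite{BK10} and \cite{Zh16}.
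The earlier bounds in the table rest on the multiplicity argument of Sarnak and Xue \cite{SX91}.
Soares \cite{So23} obtained an explicit gap for the covers $\Gamma_0(p)$ of Schottky groups and almost all primes $p$, assuming the generalized Riemann hypothesis.

\section{On averages over balls}
\label{B}

\subsection{The Selberg transform of a ball}
Let $B(x,T)$ be the ball with centre $x$ and radius $T$.
We write
\[
(A_Tu)(x)=\int_{B(x,T)}u(y)\,dy,
\qquad
k_T(x,y)=\vol\big(B(x,T)\cap B(y,T)\big).
\]
Thus $k_T\geq0$ is the kernel of $A_T^2$.
In the upper half-space model, with coordinates $(z,t)\in\R^{n-1}\times(0,\infty)$ and base point $o=(0,1)$, put
\[
b_T(s)=\int_{B(o,T)}t^{s}\,\frac{dz\,dt}{t^n}\qquad(s\in\C).
\]
By Selberg's principle \cite{Se56}, $A_T$ multiplies every solution of $\Delta u=s(2\rho-s)u$ by $b_T(s)$.
In particular $b_T(s)=b_T(2\rho-s)$.
For every discrete group $G$, the operator $A_T$ on $L^2(G\backslash\HH)$ is self-adjoint and equals the function $s(2\rho-s)\mapsto b_T(s)$ of $\Delta$.

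\begin{lem}
\label{B1}
Let $s\in[s_0,2\rho]$ and $T\geq1$.
\begin{enumerate}
\item[(a)]
$|b_T(s')|\leq b_T(s)$ for all $s'\in[\rho,s]\cup(\rho+i\R)$.
\item[(b)]
$c_1e^{sT}\leq b_T(s)\leq c_2e^{sT}$, with $c_1,c_2>0$ depending only on $n$ and $s_0$.
\end{enumerate}
\end{lem}

\begin{proof}
On the real line $b_T$ is positive, convex and symmetric about $\rho$, so it is nondecreasing on $[\rho,\infty)$.
Moreover $|b_T(s')|\leq b_T(\mathrm{Re}\,s')$.
This proves (a).

The ball $B(o,T)$ is given by $|z|^2\leq(e^T-t)(t-e^{-T})$.
We integrate over $z$ and substitute $t=e^Tv$.
With $\omega$ the volume of the unit ball of $\R^{n-1}$ this gives
\[
b_T(s)=\omega\,e^{sT}\int_{e^{-2T}}^1v^{s-n}\big((1-v)(v-e^{-2T})\big)^{\rho}\,dv .
\]
The integral is at most $\int_0^1v^{s-\rho-1}dv\leq(s_0-\rho)^{-1}$.
The part with $\frac12\leq v\leq\frac34$ is bounded below by a positive constant.
\end{proof}

By (a), $A_T$ has norm at most $b_T(s)$ on any $\Delta$-invariant closed subspace on which the spectrum of $\Delta$ lies in $[s(2\rho-s),\infty)$.

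\subsection{The spectrum of $\Gamma\backslash\HH$}
\label{B2}
We use two classical results.
\begin{itemize}
\item
Since $\delta>\rho$, the bottom of the spectrum of $\Delta$ on $L^2(\Gamma\backslash\HH)$ is $\delta(2\rho-\delta)$; see Sullivan \cite{Su87}.
\item
For a geometrically finite group, the spectrum in $[0,\rho^2)$ consists of finitely many eigenvalues of finite multiplicity; see Lax and Phillips \cite{LP82}.
\end{itemize}

\section{Vector valued eigenfunctions and Poincar\'e series}
\label{C}
In this section $G$ is one of the groups $\Gamma$ and $\Lambda$.
All representations are unitary, of finite dimension and with finite image.
The trivial representation is denoted by $1$.

\begin{defn}
A representation of $\Lambda$ is an \emph{$\NN$-representation} if it is trivial on some member of $\NN$.
\end{defn}

\subsection{Poincar\'e series}
Let $\chi_G$ be the indicator function of a fundamental domain of $G$, divided by the order of the kernel of the action of $G$.
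Then $0\leq\chi_G\leq1$, and $\sum_{\gamma\in G}\chi_G(\gamma x)=1$ almost everywhere.
For a representation $\pi$ of $G$ on $V$, let $L^2(G;\pi)$ be the Hilbert space of functions $F:\HH\to V$ with
\[
F(\gamma x)=\pi(\gamma)F(x)\quad(\gamma\in G),
\qquad
\|F\|_G^2=\int_\HH\chi_G\,|F|^2<\infty .
\]
The coordinates of $F$ are square integrable functions on the finite cover $\ker\pi\backslash\HH$.
The operators $\Delta$ and $A_T$ act coordinatewise, and we speak of eigenfunctions with parameter $s$ as before.

Let $\Omega\subset\HH$ be a ball.
We extend the elements $f$ of $L^2(\Omega;V)$ by zero to $\HH$, denote their norm by $\|f\|$, and put
\[
m(\Omega)=\#\{\gamma\in\Lambda;\ \gamma\Omega\cap\Omega\neq\emptyset\}<\infty .
\]

\begin{defn}
For $f,g\in L^2(\Omega;V)$ we define
\begin{align*}
(Pf)(x)&=\sum_{\gamma\in G}\pi(\gamma)f(\gamma^{-1}x),\\
Q_{G,\pi}(f,g)&=\sum_{\gamma\in G}\int_\Omega\int_\Omega k_T(x,\gamma y)\,\big\langle\pi(\gamma)f(y),g(x)\big\rangle\,dy\,dx ,
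\end{align*}
and $Q_{G,\pi}(f)=Q_{G,\pi}(f,f)$.
\end{defn}

The first sum is locally finite and the second is finite.

\begin{lem}
\label{C1}
For $f,g\in L^2(\Omega;V)$ and $F\in L^2(G;\pi)$ we have $Pf\in L^2(G;\pi)$ and
\begin{enumerate}
\item[(a)] $\langle Pf,F\rangle_G=\int_\Omega\langle f,F\rangle$,
\item[(b)] $\|Pf\|_G^2\leq m(\Omega)\,\|f\|^2$,
\item[(c)] $Q_{G,\pi}(f,g)=\langle A_TPf,A_TPg\rangle_G$.
\end{enumerate}
\end{lem}

\begin{proof}
The function $Pf$ is equivariant, and modulo $G$ it has compact support.
By equivariance of $F$,
\[
\langle Pf,F\rangle_G
=\sum_{\gamma\in G}\int_\HH\chi_G(x)\,\big\langle f(\gamma^{-1}x),F(\gamma^{-1}x)\big\rangle\,dx
=\int_\Omega\langle f,F\rangle .
\]
Taking $F=Pf$ gives $\|Pf\|_G^2=\sum_\gamma\int\langle f(x),\pi(\gamma)f(\gamma^{-1}x)\rangle\,dx$.
At most $m(\Omega)$ terms are nonzero, and each is at most $\|f\|^2$ in absolute value.
Finally,
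\[
(A_T^2Pf)(x)=\sum_{\gamma\in G}\int_\Omega k_T(x,\gamma y)\,\pi(\gamma)f(y)\,dy ,
\]
so (a) shows that $Q_{G,\pi}(f,g)=\langle A_T^2Pf,Pg\rangle_G$.
\end{proof}

\subsection{From covers to representations}

\begin{lem}
\label{C2}
Let $N\in\NN$, and let $u$ be an eigenfunction on $(\Gamma\cap N)\backslash\HH$ with parameter $s$.
Let $M\subset\Lambda$ be a subgroup which acts trivially in every irreducible representation $\pi$ of $\Lambda/N$ for which $L^2(\Gamma;\pi)$ contains a nonzero eigenfunction with parameter $s$.
Then $u$ is invariant under $\Gamma\cap M$.
\end{lem}

\begin{proof}
Let $(e_{\gamma N})$ be the standard basis of the left regular representation $\C[\Lambda/N]$, and put
\[
F(x)=\sum_{\gamma\in\Gamma/(\Gamma\cap N)}u(\gamma^{-1}x)\,e_{\gamma N}.
\]
This is an eigenfunction with parameter $s$ in $L^2(\Gamma;\C[\Lambda/N])$, and $u$ is its coordinate at $e_N$.
Decompose $\C[\Lambda/N]$ into irreducible representations of $\Lambda/N$.
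By assumption $M$ acts trivially on each summand in which $F$ has a nonzero component.
Hence $F(\gamma x)=F(x)$ for $\gamma\in\Gamma\cap M$.
\end{proof}

\textit{Remark.}
The passage to vector valued functions is standard; for cusp forms on Hecke congruence subgroups see \cite[\S3]{Mu06}.
Note that we decompose with respect to $\Lambda$.
The restriction of $\pi$ to $\Gamma$ may be reducible, and no strong approximation theorem for $\Gamma$ is needed.

\subsection{The mass of an eigenfunction on a ball}
The next lemma plays the part of the collar lemmas in \cite{Ga02} and \cite{Ma15}.

\begin{lem}
\label{C3}
There are a ball $\Omega$ and a constant $c_3>0$, depending only on $\Gamma$ and $s_0$, with the following property.
If $\pi$ is a representation of $\Gamma$ and $F\in L^2(\Gamma;\pi)$ is an eigenfunction with parameter $s\geq s_0$ and $\|F\|_\Gamma=1$, then
\[
\int_\Omega|F|^2\geq c_3 .
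\]
\end{lem}

\begin{proof}
Put $\lambda'=s_0(2\rho-s_0)$ and choose $\lambda''\in(\lambda',\rho^2)$.
By \S\ref{B2} the spectral subspace of $L^2(\Gamma;1)$ belonging to $[0,\lambda'']$ has a finite orthonormal basis $\varphi_1,\ldots,\varphi_J$ with $J\geq1$.
Put $\eta=\big((1-\lambda'/\lambda'')/J\big)^{1/2}$, and take $\Omega$ so large that
\[
\int_{\HH\setminus\Omega}\chi_\Gamma\,|\varphi_j|^2\leq\frac{\eta^2}{4}\qquad(j=1,\ldots,J).
\]

The function $v=|F|$ is a unit vector in $L^2(\Gamma;1)$.
It is locally Lipschitz, and $|\nabla v|\leq|\nabla F|$ almost everywhere.
Therefore
\[
\int_\HH\chi_\Gamma\,|\nabla v|^2\leq\int_\HH\chi_\Gamma\,|\nabla F|^2=s(2\rho-s)\leq\lambda' .
\]
As $\Gamma\backslash\HH$ is complete, $v$ lies in the form domain of $\Delta$.
The spectral theorem gives
\[
\lambda''\Big(1-\sum_{j}|\langle v,\varphi_j\rangle_\Gamma|^2\Big)\leq\lambda' ,
\]
so $|\langle v,\varphi_j\rangle_\Gamma|\geq\eta$ for some $j$.
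We split this inner product into the integrals over $\Omega$ and over its complement.
The Cauchy--Schwarz inequality then yields $\eta\leq(\int_\Omega v^2)^{1/2}+\eta/2$.
Hence we may take $c_3=\eta^2/4$.
\end{proof}

\section{On tensor squares}
\label{D}
In this section $\Omega$ is any ball, $m=m(\Omega)$ and $T\geq1$.

\subsection{Bounds for the forms $Q$}

\begin{lem}
\label{D1}
Let $f$ be a square integrable function on $\Omega$ with values in the space of the representation in question.
\begin{enumerate}
\item[(a)] $Q_{\Gamma,1}(f)\leq m\,b_T(\delta)^2\,\|f\|^2$.
\item[(b)] $Q_{\Lambda,1}(f)\leq m\,b_T(2\rho)^2\,\|f\|^2$.
\item[(c)] $Q_{\Lambda,\sigma}(f)\leq m\,b_T(s_0)^2\,\|f\|^2$ for every $\NN$-representation $\sigma$ without nonzero invariant vectors.
\end{enumerate}
\end{lem}

\begin{proof}
By Lemma~\ref{C1} it suffices to bound the norm of $A_T$, and by Lemma~\ref{B1}(a) it suffices to bound the spectrum of $\Delta$ from below.
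For (a) we use Sullivan's theorem, and for (b) we use $\Delta\geq0$.

For (c) let $\sigma$ be trivial on $N\in\NN$, and let $F\in L^2(\Lambda;\sigma)$.
Since $N$ is normal, the integral of $F$ over $N\backslash\HH$ is a $\Lambda$-invariant vector, so it vanishes.
Thus the coordinates of $F$ are orthogonal to the constants in $L^2(N\backslash\HH)$, and property~3 applies to them.
\end{proof}

\subsection{Passing from $\Gamma$ to $\Lambda$}
Let $\pi$ be an irreducible $\NN$-representation on a space $V$ of dimension $d$.
We realize $\pi\otimes\overline\pi$ as the representation $\Ad\pi$ on $\mathrm{End}(V)$, with the inner product $\tr(XY^*)$ and the action $X\mapsto\pi(\gamma)X\pi(\gamma)^{-1}$.

\begin{defn}
For $v\in V$ let $v^\sharp\in\mathrm{End}(V)$ be $|v|$ times the orthogonal projection onto $\C v$.
For $f\in L^2(\Omega;V)$ put $f^\sharp(x)=f(x)^\sharp$.
\end{defn}

The norm and the trace of $v^\sharp$ are both equal to $|v|$.
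For all $v,w\in V$ and $\gamma\in\Lambda$ we have
\begin{equation}
\label{D2}
\big\langle\Ad\pi(\gamma)v^\sharp,w^\sharp\big\rangle\geq0,
\qquad
|\langle\pi(\gamma)v,w\rangle|^2=|v|\,|w|\,\big\langle\Ad\pi(\gamma)v^\sharp,w^\sharp\big\rangle .
\end{equation}

\begin{lem}
\label{D3}
For $f\in L^2(\Omega;V)$ we have
\[
Q_{\Lambda,\Ad\pi}(f^\sharp)\leq m\Big(\frac{b_T(2\rho)^2}{d}+b_T(s_0)^2\Big)\|f\|^2 .
\]
\end{lem}

\begin{proof}
The space $\mathrm{End}(V)$ is the orthogonal sum of the scalars and of the endomorphisms of trace zero.
Accordingly $\Ad\pi=1\oplus\sigma$.
Here $\sigma$ is an $\NN$-representation, and by Schur's lemma it has no nonzero invariant vectors.
The scalar component of $f^\sharp(x)$ is $d^{-1}|f(x)|\,\mathrm{id}_V$, which has norm $d^{-1/2}|f(x)|$.
The other component has norm at most $|f(x)|$.
The form $Q$ is additive over the two summands, so the claim follows from Lemma~\ref{D1}(b) and~(c).
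\end{proof}

\begin{prop}
\label{D4}
For $f\in L^2(\Omega;V)$ we have
\[
Q_{\Gamma,\pi}(f)^2\leq m^2\,b_T(\delta)^2\Big(\frac{b_T(2\rho)^2}{d}+b_T(s_0)^2\Big)\|f\|^4 .
\]
\end{prop}

\begin{proof}
We apply the Cauchy--Schwarz inequality on $\Gamma\times\Omega\times\Omega$, with the nonnegative weight $k_T(x,\gamma y)$.
By the identity in (\ref{D2}),
\[
Q_{\Gamma,\pi}(f)^2\leq Q_{\Gamma,1}(|f|)\;Q_{\Gamma,\Ad\pi}(f^\sharp).
\]
By the inequality in (\ref{D2}), every term of the sum defining $Q_{\Lambda,\Ad\pi}(f^\sharp)$ is nonnegative.
Hence
\[
Q_{\Gamma,\Ad\pi}(f^\sharp)\leq Q_{\Lambda,\Ad\pi}(f^\sharp).
\]
Now use Lemma~\ref{D1}(a) and Lemma~\ref{D3}.
\end{proof}

\textit{Remark.}
That $\Ad\pi$ inherits a spectral gap from the regular representation is the observation behind Harrow's quantum expanders \cite{Ha08}.
The idea of exploiting the large dimension of $\pi$ goes back to \cite{SX91}.
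The gap of the ambient lattice was used for subgroups of infinite index by Shalom \cite{Sh97}, and by Magee \cite{Ma15} in counting lattice points.

\subsection{Representations of bounded dimension}
The following argument is familiar from groups with property~(T); compare \cite{Wa75}.

\begin{lem}
\label{D5}
For each $d$ there are, up to isomorphism, only finitely many irreducible $\NN$-representations of dimension $d$.
\end{lem}

\begin{proof}
Put $\kappa(\gamma)=\int_\Omega\int_\Omega k_T(x,\gamma y)\,dy\,dx$ for $\gamma\in\Lambda$.
This function is nonnegative and has finite support $S$.
Let $\mathbf{1}_\Omega$ be the indicator function of $\Omega$.
Projecting $A_TP\mathbf{1}_\Omega$ onto the constants and using Lemma~\ref{C1}, we get
\[
\sum_{\gamma\in\Lambda}\kappa(\gamma)=Q_{\Lambda,1}(\mathbf{1}_\Omega)\geq b_T(2\rho)^2\,\frac{\vol(\Omega)^2}{\int_\HH\chi_\Lambda}.
\]
Since $s_0<2\rho$, Lemma~\ref{B1}(b) lets us fix $T$ so large that
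\[
m\,b_T(s_0)^2\vol(\Omega)\leq\tfrac12\sum_{\gamma\in\Lambda}\kappa(\gamma).
\]

Let $\pi$ and $\pi'$ be nonisomorphic irreducible $\NN$-representations on $\C^d$.
By property~2, $\sigma(\gamma)X=\pi(\gamma)X\pi'(\gamma)^{-1}$ defines an $\NN$-representation, and by Schur's lemma it has no nonzero invariant vectors.
Lemma~\ref{D1}(c), applied to $f=d^{-1/2}\,\mathbf{1}_\Omega\cdot\mathrm{id}$, gives
\[
\sum_{\gamma\in\Lambda}\kappa(\gamma)\,\frac{\tr\big(\pi(\gamma)\pi'(\gamma)^{-1}\big)}{d}\leq\tfrac12\sum_{\gamma\in\Lambda}\kappa(\gamma).
\]
So for some $\gamma\in S$ the normalized trace has real part at most $\frac12$, and then $\pi(\gamma)-\pi'(\gamma)$ has operator norm at least $\frac12$.
The compact space $\mathrm{U}(d)^S$ contains no infinite family of points separated in this way.
\end{proof}

\section{Main result}
\label{E}
In \S\ref{Ea} we treat one representation and then the whole family of covers.
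In \S\ref{Eb} and \S\ref{Ec} we specialize to dimensions two and three.

\subsection{The spectral gap for $\Gamma\cap N$}
\label{Ea}

\begin{prop}
\label{E1}
There is a constant $C$, depending only on $\Gamma$, $\Lambda$ and $s_0$, with the following property.
If $\pi$ is an irreducible $\NN$-representation of dimension $d\geq2$ and $L^2(\Gamma;\pi)$ contains a nonzero eigenfunction with parameter $s$, then
\[
s\leq\frac{\delta+s_0}{2}+\frac{C}{\log d}.
\]
\end{prop}

\begin{proof}
Define $T$ by $e^{2(2\rho-s_0)T}=d$.
Since $s\leq2\rho$, any bounded range of $d$ is covered by enlarging $C$, so we may assume $T\geq1$.
Since $\delta>s_0$, we may also assume $s\geq s_0$.

Let $F$ be the eigenfunction, normalized by $\|F\|_\Gamma=1$.
Take $\Omega$ from Lemma~\ref{C3} and let $f$ be the restriction of $F$ to $\Omega$, so that $\|f\|^2\geq c_3$.
By Lemma~\ref{C1},
\[
Q_{\Gamma,\pi}(f)=\|A_TPf\|_\Gamma^2
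\geq|\langle Pf,A_TF\rangle_\Gamma|^2
=b_T(s)^2\,\|f\|^4 .
\]
We insert this in Proposition~\ref{D4} and divide by $\|f\|^4$.
The result is
\[
c_3^2\,b_T(s)^4\leq m(\Omega)^2\,b_T(\delta)^2\Big(\frac{b_T(2\rho)^2}{d}+b_T(s_0)^2\Big).
\]
By Lemma~\ref{B1}(b) and the choice of $T$, the bracket is at most $2c_2^2e^{2s_0T}$.
Hence
\[
e^{4sT}\leq C'\,e^{2(\delta+s_0)T},
\qquad
C'=\frac{2\,m(\Omega)^2\,c_2^4}{c_1^4\,c_3^2}.
\]
Taking logarithms and dividing by $4T=2(\log d)/(2\rho-s_0)$ proves the claim.
\end{proof}

\begin{theorem}
\label{E2}
Let $\Lambda$, $\NN$ and $s_0$ have the properties 1--3 of \S\ref{A}, and let $\Gamma\subset\Lambda$ be geometrically finite with critical exponent $\delta>s_0$.
For every $\varepsilon>0$ there is an $N_0\in\NN$ such that, for all $N\in\NN$, every eigenfunction on $(\Gamma\cap N)\backslash\HH$ with parameter
\[
s>\frac{\delta+s_0}{2}+\varepsilon
\]
is invariant under $\Gamma\cap NN_0$.
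\end{theorem}

\begin{proof}
Choose $d_0\geq2$ with $C/\log d_0\leq\varepsilon$.
By Lemma~\ref{D5} and property~2 there is an $N_0\in\NN$ which acts trivially in all irreducible $\NN$-representations of dimension less than $d_0$.

Let $\pi$ be an irreducible representation of $\Lambda/N$ such that $L^2(\Gamma;\pi)$ contains a nonzero eigenfunction with parameter $s$.
Proposition~\ref{E1} shows that $\dim\pi<d_0$, so $\pi$ is trivial on $NN_0$.
The theorem follows from Lemma~\ref{C2} with $M=NN_0$.
\end{proof}

\subsection{Subgroups of $\SL(\Z)$}
\label{Eb}
For a group of integral matrices we indicate the kernel of reduction modulo $q$ by appending $(q)$.

\begin{cor}
\label{E3}
Let $\Gamma\subset\SL(\Z)$ be finitely generated with $\delta>\frac{39}{64}$, and let $\varepsilon>0$.
There is an integer $q_0\geq1$ such that, for every $q\geq1$, every eigenfunction on $\Gamma(q)\backslash\HH^2$ with parameter
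\[
s>\frac\delta2+\frac{39}{128}+\varepsilon
\]
is invariant under $\Gamma(\gcd(q,q_0))$.
\end{cor}

\begin{proof}
Finitely generated Fuchsian groups are geometrically finite.
We apply Theorem~\ref{E2} with $\Lambda=\SL(\Z)$, $s_0=\frac{39}{64}$ and $N_0=\Lambda(q_0)$, and use $\Lambda(q)\Lambda(q_0)=\Lambda(\gcd(q,q_0))$.
\end{proof}

\noindent\textit{Remarks.}
\begin{itemize}
\item
If $\Gamma$ has finite index, then $\delta=1$.
Up to $\varepsilon$, the new eigenvalues are then at least $\frac{103}{128}\cdot\frac{25}{128}=0.1571\ldots$, in place of $\frac5{36}=0.1388\ldots$.
\item
Selberg's eigenvalue conjecture would allow any $s_0>\frac12$.
It would give the bound $\frac\delta2+\frac14+\varepsilon$ for all $\delta>\frac12$, and hence $\frac3{16}-\varepsilon$ for the new eigenvalues of every subgroup of finite index.
Unconditionally, our method says nothing for $\delta\leq\frac{39}{64}$.
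\end{itemize}

Sieve applications use the gap in the following form.
Fix a continuous function $\psi\geq0$ on $\HH^2$ with compact support, and put
\[
w_T(\gamma)=\iint_{\dist(x,\gamma y)\leq T}\psi(x)\psi(y)\,dx\,dy .
\]

\begin{cor}
\label{E4}
In Corollary~\ref{E3} assume that $s_*=\frac\delta2+\frac{39}{128}+\varepsilon$ is less than $\delta$.
For $\gcd(q,q_0)=1$, $\gamma_0\in\Gamma$ and $T\geq1$ we have
\[
\sum_{\gamma\in\gamma_0\Gamma(q)}w_T(\gamma)
=\frac1{[\Gamma:\Gamma(q)]}\sum_{\gamma\in\Gamma}w_T(\gamma)+O\big(e^{s_*T}\big),
\]
with an implied constant independent of $q$, $\gamma_0$ and $T$.
\end{cor}

\begin{proof}
Write the regular representation of $\Gamma/\Gamma(q)$ as $1\oplus\sigma$.
Let $v$ and $v'$ be the components in $\sigma$ of the basis vectors belonging to $\Gamma(q)$ and $\gamma_0\Gamma(q)$.
Unfolding as in Lemma~\ref{C1}, we see that the error term equals
\[
\sum_{\gamma\in\Gamma}w_T(\gamma)\langle\sigma(\gamma)v,v'\rangle
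=\big\langle A_TP(\psi v),P(\psi v')\big\rangle_\Gamma .
\]
By \S\ref{B2}, applied to $\Gamma(q)$, the spectrum of $L^2(\Gamma;\sigma)$ below $\frac14$ consists of eigenvalues.
An eigenfunction with parameter $s>s_*$ has $\Gamma$-invariant coordinates by Corollary~\ref{E3}.
Its values are therefore invariant vectors of $\sigma$, so it vanishes.
Hence $A_T$ has norm at most $b_T(s_*)$ on $L^2(\Gamma;\sigma)$, and Lemmas~\ref{B1}(b) and~\ref{C1}(b) finish the proof.
\end{proof}

Section~\ref{D} also gives a bound for arbitrary sets of matrices, for instance for balls in a semigroup.

\begin{cor}
\label{E5}
Let $S\subset\SL(\Z)$ be a nonempty set of matrices of Frobenius norm at most $R$.
Let $q\geq1$, and let $\pi$ be an irreducible representation of $\SL(\Z/q\Z)$ of dimension $d$.
Then, in operator norm and with an absolute implied constant,
\[
\Big\|\frac1{|S|}\sum_{\gamma\in S}\pi(\gamma)\Big\|^2\ll\frac{R^2/d+R^{39/32}}{|S|}.
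\]
\end{cor}

\begin{proof}
Take $\Lambda=\SL(\Z)$, $\Omega=B(i,1)$ and $T=\log R+2$.
For $\gamma\in S$ we have $\dist(i,\gamma i)\leq2\log R$.
For $x,y\in\Omega$ this gives $\dist(x,\gamma y)\leq2T-2$, and so $k_T(x,\gamma y)\geq\vol(\Omega)$.
For unit vectors $v$ and $w$ it follows from (\ref{D2}) that
\[
\vol(\Omega)^3\sum_{\gamma\in S}|\langle\pi(\gamma)v,w\rangle|^2
\leq Q_{\Lambda,\Ad\pi}\big(\mathbf{1}_\Omega v^\sharp,\mathbf{1}_\Omega w^\sharp\big).
\]
The form on the right is positive semidefinite by Lemma~\ref{C1}(c).
By the Cauchy--Schwarz inequality and Lemmas~\ref{D3} and~\ref{B1}(b), the right hand side is $O(R^2/d+R^{39/32})$.
The Cauchy--Schwarz inequality on $S$ now gives the claim.
\end{proof}

\subsection{Kleinian groups and the Apollonian group}
\label{Ec}
With $\Lambda=\SL(\OO)$ and $s_0=\frac{39}{32}$, the proof of Corollary~\ref{E3} gives the following statement.

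\begin{cor}
\label{E6}
Let $\Gamma\subset\SL(\OO)$ be geometrically finite with $\delta>\frac{39}{32}$, and let $\varepsilon>0$.
There is a nonzero ideal $\mathfrak q_0$ of $\OO$ such that, for every nonzero ideal $\mathfrak q$, every eigenfunction on $\Gamma(\mathfrak q)\backslash\HH^3$ with parameter $s>\frac\delta2+\frac{39}{64}+\varepsilon$ is invariant under $\Gamma(\mathfrak q+\mathfrak q_0)$.
\end{cor}

The Descartes form $D(x)=2\sum_{i=1}^4x_i^2-\big(\sum_{i=1}^4x_i\big)^2$ has signature $(3,1)$.
We identify $\HH^3$ with one sheet of $D=-1$.
The \emph{Apollonian group} $\mathcal A$ is generated by the four reflections which replace one coordinate $x_i$ by $2\sum_{j\neq i}x_j-x_i$.
It is geometrically finite, and its critical exponent is the Hausdorff dimension of the Apollonian gasket; see \cite{KO11}.
By \cite{VW25} this dimension lies between $1.3056$ and $1.3057$.

\begin{cor}
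\label{E7}
There is an integer $q_0\geq1$ such that, for every $q\geq1$, every eigenfunction on $\mathcal A(q)\backslash\HH^3$ with parameter $s>1.2623$ is invariant under $\mathcal A(q_0)$.
\end{cor}

\begin{proof}
Let $\Lambda$ be the group of integral isometries of $D$ which preserve the chosen sheet, and let $\NN$ consist of the groups $\Lambda(q)$.
Properties 1 and 2 hold.
The spin group of $D$ is $\SL$ over $\Q(i)$, regarded as a group over $\Q$; see \cite{BK14}.
The spin homomorphism is defined over $\Q$, so it maps some principal congruence subgroup of $\SL(\Z[i])$ into $\Lambda(q)$.
Thus $\Lambda(q)\backslash\HH^3$ has a finite cover to which \cite{BB11} applies, and property~3 holds with $s_0=\frac{39}{32}$.
Since $\delta>1.3056>\frac{39}{32}$ and $\frac12\big(1.3057+\frac{39}{32}\big)<1.2623$, the claim follows from Theorem~\ref{E2}.
\end{proof}

\noindent\textit{Remarks.}
\begin{itemize}
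\item
The bottom of the spectrum of $\mathcal A(q)\backslash\HH^3$ is $0.9065\ldots$.
By Corollary~\ref{E7}, only finitely many numbers below $0.931$ occur as eigenvalues in the whole congruence tower.
As in \cite{Ga02}, these finitely many eigenvalues are not located.
\item
If the Ramanujan conjecture holds, the number $\frac12(\delta+s_0)$ cannot be lowered in general.
Indeed, for $\Gamma$ of finite index in $\SL(\OO)$, Theorem~\ref{E2} then gives the bound $\frac32+\varepsilon$.
On the other hand, let $\Gamma$ be the kernel of Kubota's quadratic character \cite{Ku69}.
The unary theta series are eigenfunctions with parameter $\frac32$ on the covers $\Gamma(\mathfrak q)\backslash\HH^3$, and they span a space of infinite dimension.
\end{itemize}

\end{document}
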